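\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\bL}{\overline L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The essential singularity of the slow bond TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Slowing one edge of the Totally Asymmetric Simple Exclusion Process from rate $1$ to rate $1-\e$ lowers the maximal current. Sarkar, Sly and Zhang showed that the loss is smaller than every power of $\e$. We prove that it lies between $e^{-C/\e}$ and $e^{-c/\e}$, which is the order predicted by Costin, Lebowitz, Speer and Troiani. We work with Last Passage Percolation with a reinforced diagonal. The upper bound comes from an exact formula for the response of the stationary model to one diagonal weight. The lower bound comes from a renormalisation in which nearly optimal detours repeatedly amplify the reinforcement.
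\end{abstract}

\section{Introduction}

The Totally Asymmetric Simple Exclusion Process (TASEP) on $\Z$ with unit jump rates carries a current of at most $\frac14$. Janowsky and Lebowitz \cite{JL} asked what happens to this value when a single edge has rate $1-\e$. Simulations suggested that a weak enough slow bond has no effect \cite{HTdN}. Basu, Sidoravicius and Sly \cite{BSS} proved that, on the contrary, the current drops for every $\e>0$.

The problem has an equivalent form in Last Passage Percolation (LPP). Give the vertices of $\Z^2$ independent exponential weights, of rate $1-\e$ on the diagonal and rate $1$ elsewhere. Let $T^\e_n$ be the largest weight of an up-right path from $(0,0)$ to $(n,n)$, and set
\[
\Xi(\e)=\lim_{n\to\infty}\frac1n\E[T^\e_n]-4 .
\]
The maximal current is $1/(4+\Xi(\e))$, so its deficit is comparable to $\Xi(\e)$.

From a series expansion, Costin, Lebowitz, Speer and Troiani \cite{CLST} predicted a deficit of order $e^{-a/\e}$, with $a\approx2$. This fits the physical picture in which a defect line is a marginally relevant perturbation of a directed polymer \cite{TL,HN}. The best upper bound we know of is that of Sarkar, Sly and Zhang \cite{SSZ}, who proved $\Xi(\e)=O(\e^C)$ for every $C$. They note that the argument of \cite{BSS}, which is not quantitative, could give no lower bound better than $e^{-C/\e^2}$. They leave the order $e^{-c/\e}$ open. We establish it from both sides.

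\begin{maintheorem}\label{t:main}
There are constants $0<c<C<\infty$ such that, for all sufficiently small $\e>0$,
\[
e^{-C/\e}\le\Xi(\e)\le e^{-c/\e}.
\]
\end{maintheorem}

The proof does not use the main theorems of \cite{BSS} or \cite{SSZ}. It does not show that $\e\log\Xi(\e)$ converges, so the value of $a$ remains open.

\subsection{Proof Sketch}

Heuristically, reinforcement adds $gn^{1/3}$ to passage times at scale $n$, where $g$ starts at $\e$ and grows by order $g^2$ each time $n$ doubles. It therefore reaches order one after about $1/\e$ doublings. The two bounds make this precise in different ways.

For the upper bound, let $q$ be the average influence of a diagonal weight on the reinforced passage time, so that $\Xi$ is at most about $\e q$. We express $q$ as a covariance and remove the reinforcement from the next $e^K$ diagonal vertices, one at a time. Each resulting term is the expected gain from one reinforced vertex, weighted by a response function of the \emph{unperturbed} stationary model. Weber's interchangeability theorem for queues \cite{Web} converts a variant of this response into a geodesic local time. It plays the role that tilt symmetry has in \cite{HN}. Every dyadic scale then contributes $O(1)$, and we obtain essentially $q\le CK\e q+e^{-cK}$. We take $K=c/\e$.

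For the lower bound we follow \cite{BSS} in averaging over the position of the reinforced line and in switching to nearly optimal paths. The new point is to feed the gain back into the argument. Suppose that all geodesics of some length gain $g$ per row, summed over the positions of the line. Within $C/g$ further scales, a typical point of a geodesic has a detour cheap enough for this gain to pay for it. Taking such detours improves $g$ to $(1+c)g$. The total number of scales is a geometric series of order $1/\e$. We find detours as second peaks of a random walk profile. We control their shape through the dual weights, which are independent of that profile.

\subsection*{Organisation of the paper}
Section \ref{s:prelim} collects notation and known results. Section \ref{s:resp} studies the response to a diagonal weight. Theorem \ref{t:main} is proved in Section \ref{s:main}, assuming an estimate on detours which is the subject of Section \ref{s:det}.

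\section{Notation and Preliminaries}\label{s:prelim}

Let $\xi(v)$, $v\in\Z^2$, be independent exponentials of mean $1$. Let $T_{u,v}$ be the largest weight of an up-right path from $u$ to $v$; the maximiser is the \emph{geodesic}. Write $e_1,e_2$ for the unit vectors and $\mathbf n=(n,n)$. \emph{Row} $k$ is $\Z\times\{k\}$. The \emph{offset} of $(m,k)$ is $ad(m,k)=m-k$, and $\langle y,k\rangle$ is the vertex of row $k$ with offset $y$.

If $v$ lies $n\ge1$ rows above $u$ and $\Delta=ad(v)-ad(u)$, put
\[
L(u,v)=T_{u+e_2,v},\qquad \bL(u,v)=L(u,v)-4n-2\Delta .
\]
Accordingly, paths from $u$ begin with an up step and do not collect $\xi(u)$. Weights then add under concatenation. We describe a path by its \emph{positions} $\gamma(k)$, the offsets of its last vertex in each row $k$. We also put $\phi_n(y)=\min\{y^2/n,|y|\}$.

Assume $\e\le1/2$. Let $\zeta(v)$ be further independent variables, equal to $0$ with probability $1-\e$ and exponential of rate $1-\e$ otherwise. Then $\xi(v)+\zeta(v)$ is exponential of rate $1-\e$. Write $L^{[a]}$ for passage times after adding $\zeta$ along the line $ad=a$. By superadditivity,
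\begin{equation}\label{e:super}
4+\Xi(\e)=\lim_n n^{-1}\E L^{[0]}(\mathbf 0,\mathbf n)=\sup_n n^{-1}\E L^{[0]}(\mathbf 0,\mathbf n).
\end{equation}
The constants $c,C>0$ may change from line to line and never depend on $\e$. We ignore rounding where it is harmless.

\subsection{Results on the unperturbed LPP}

For $m/n$ in a compact subset of $(0,\infty)$, the probability that $T_{\mathbf 0,(m,n)}$ differs from $(\sqrt m+\sqrt n)^2$ by more than $xn^{1/3}$ is at most $Ce^{-cx}$ \cite{LR}. The same bound holds for the largest such deviation over all pairs of endpoints in the first and last thirds of a parallelogram of such a slope, of length of order $n$ and width of order $n^{2/3}$ \cite[Theorem 4.2]{BGZ}. We use these estimates in the following form.

\begin{lemma}\label{l:tails}
Let $U_n=\{\langle y,k\rangle:|y|\le n^{2/3},\ -2n\le k\le-n\}$. There is $c_0>0$ such that, for $n\ge1$ and $x\ge0$, each of these events has probability at most $Ce^{-cx}$:
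\begin{enumerate}
\item[(i)] $\bL(u,v)>xn^{1/3}-c_0\phi_n(\Delta)$ for some $u\in U_n$ and some $v$ in row $0$;
\item[(ii)] $\bL(u,v)<-xn^{1/3}$ for some $u\in U_n$ and some $v$ in row $0$ that can be reached from $u$ and has $|ad(v)|\le n^{2/3}$;
\item[(iii)] $\bL(u,v)<-\Delta^2/(2n)-xn^{1/3}$, for given $u,v$ that are $n$ rows apart with $|\Delta|\le n/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Across $n'\in[n,2n]$ rows, the centring above corresponds to the value $-(\sqrt{n'+\Delta}-\sqrt{n'})^2$ of $\bL$, which is at most $-\phi_n(\Delta)/10$. Parts (ii) and (iii) follow directly. In (i), the pairs with $|\Delta|\le n/2$ and $\lfloor|\Delta|n^{-2/3}\rfloor=i$ are covered by $O(1+i)$ parallelograms, each contributing $Ce^{-c(x+i^2)}$. If $|\Delta|>n/2$, bound $L$ by an increment of the function $H^\theta$ of Lemma \ref{l:bus}, with $\theta$ a small constant of sign opposite to $\Delta$. This increment is a horizontal plus a vertical sum of i.i.d.\ exponentials, with mean at most $4n'+2\Delta-c|\Delta|$. So such a pair contributes $Ce^{-c(xn^{1/3}+|\Delta|)}$, and we sum over the pairs.
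\end{proof}

\begin{lemma}\label{l:loc}
Let $\cN$ be the largest number of diagonal vertices visited by a geodesic within $n$ given consecutive rows. Then $\E\exp(c(n^{-1/3}\cN)^{3/2})\le C$.
\end{lemma}
\begin{proof}
The bound $\P[\cN>xn^{1/3}]\le Ce^{-cx}$ is \cite[Lemma 2.18]{GZ}, proved there by the method of \cite{SSZ}. Split the rows into $k\le n$ nearly equal groups. Then $\cN$ is at most the sum of the $k$ corresponding variables, which are independent. Hence $\P[\cN>Ck(n/k)^{1/3}]\le e^{-k}$. Take $k$ of order $x^{3/2}$, and note that $\cN\le n$ always.
\end{proof}

\subsection{Busemann functions and dual weights}

The next lemma is taken from \cite{FS}, with the fluctuation bound in (ii) from \cite{BCS}.

\begin{lemma}\label{l:bus}
For $|\theta|\le1/2$ there are functions $H^\theta$ on $\Z^2$, defined up to additive constants, with
\begin{equation}\label{e:rec}
H^\theta(v)=\max\{H^\theta(v-e_1),H^\theta(v-e_2)\}+\xi(v).
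\end{equation}
Their increments $I^\theta(v)=H^\theta(v)-H^\theta(v-e_1)$ are nondecreasing in $\theta$, and the following hold.
\begin{enumerate}
\item[(i)] Along a row, the $I^\theta$ are i.i.d.\ exponentials of mean $2+\theta$, determined by the weights in and below that row. Along a column, the increments of $H^\theta$ are i.i.d.\ exponentials of mean $(2+\theta)/(1+\theta)$.
\item[(ii)] Following the maximiser in \eqref{e:rec} gives coalescing backward geodesics. Over $n$ rows their offset changes by $n(1-(1+\theta)^{-2})+O(n^{2/3})$ in probability, uniformly in $\theta$.
\item[(iii)] For $\theta>0$, the pair $(I^{-\theta},I^\theta)$ on a row has the law of the service and inter-departure times of a stationary queue, with customers ordered from left to right, whose inter-arrival times are independent exponentials of mean $2+\theta$.
\end{enumerate}
\end{lemma}

Write $H=H^0$ and $I=I^0$, normalised by $H(\mathbf 0)=0$. For $z\in\Z$ put $H(z)=H(z,0)$ and $h(z)=H(z)-2z$. Let $\Gamma_y$ be the backward geodesic of $H$ from $(y,0)$. The \emph{dual weights} are
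\[
\hat\xi(v)=\min\{H(v+e_1),H(v+e_2)\}-H(v).
\]
By Burke's theorem (see \cite{BCS,FS}), the dual weights below row $0$ are i.i.d.\ exponentials of mean $1$, independent of $h$. More generally, suppose that the weights of a row $k\le0$ are given mean $\mu\in(0,2)$, and that $H$ is recomputed from row $k-1$ by \eqref{e:rec}. Then the increments on each row keep their law, and the only change in the preceding statement is that the dual weights of row $k-1$ have mean $\mu$.

Let $\hat T$ denote dual passage times. For $w$ below row $0$,
\begin{equation}\label{e:dual}
-H(w)=\max_z\{\hat T_{w,(z,-1)}-H(z)\}.
\end{equation}
The maximum is attained by the path that always steps to the neighbour with smaller $H$. Call the maximiser $Z(w)$. This path steps up from $v$ exactly when the backward geodesic steps down from $v+e_1+e_2$. After a shift by $(\frac12,\frac12)$ it is therefore never crossed by a backward geodesic (compare \cite{Pim}). Thus, for $k<0$,
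\begin{equation}\label{e:cross}
\Gamma_y(k)\le x\quad\Longleftrightarrow\quad y\le Z(\langle x,k\rangle).
\end{equation}

\begin{lemma}\label{l:exit}
For $x\in\Z$ and $n\ge1$ there is a function $\cR\ge0$ of the dual weights below row $0$, with $\E\cR^3\le C$, such that $Z=Z(\langle x,k\rangle)$ satisfies
\[
c_0\phi_n(Z-x)\le\cR n^{1/3}+|h(Z)-h(x)|\qquad\text{for all }-n\le k<0 .
\]
\end{lemma}
\begin{proof}
Compare $z=Z$ with $z=x$ in \eqref{e:dual}. For each dyadic $n'\le n$, apply Lemma \ref{l:tails}(i),(ii) to the dual weights and to $n'\le|k|\le2n'$. Use $\phi_{n'}\ge\phi_n$, and add up the errors, which are of order $(n')^{1/3}$.
\end{proof}

\section{Response to a diagonal weight}\label{s:resp}

In this section $F$ is any measurable function of $h$ with values in $[0,1]$. For $s\ge1$ let $v_s=(1-s,1-s)$ and
\begin{equation}\label{e:D}
D_s=H\big(Z(\langle1,-s\rangle)\big)-H\big(Z(\langle0,-s\rangle)\big)=\sum_{y:\,\Gamma_y(-s)=1}I(y,0).
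\end{equation}
The second equality is \eqref{e:cross}. Every $\Gamma_y$ appearing in the sum passes through $v_s$.

\begin{proposition}\label{p:id}
Let $\Cov_\mu$ denote covariance when the weights in the row of $v_s$ have mean $\mu$. Then
\[
\frac{d}{d\mu}\Big|_{\mu=1}\Cov_\mu(\xi(v_s),F)=\frac1s\,\E\big[F\,(D_s-I(v_s-e_2))\big]\le\frac1s\,\E[FD_s].
\]
\end{proposition}
\begin{proof}
Put $w_x=\langle x,-s\rangle$, so that $I(v_s-e_2)=H(w_1)-H(w_0)$. Adding \eqref{e:rec} at $v_s$ to the definition of $\hat\xi(w_0)$ gives
\[
\xi(v_s)-\hat\xi(w_0)=I(v_s)-I(v_s-e_2).
\]
The variable $\hat\xi(w_0)$ has mean $\mu$ and is independent of $h$. So the covariance equals $\E_\mu[F(I(v_s)-I(v_s-e_2))]$. By \eqref{e:dual}, $I(v_s)$ is a function of $h$ and the dual weights in rows $1-s,\dots,-1$, so $\E_\mu[FI(v_s)]$ does not depend on $\mu$.

Fix $h$. Let $\psi_x(\mu_1,\dots,\mu_s)$ be the expectation of the right side of \eqref{e:dual} at $w_x$, when the dual rows $-s,\dots,-1$ have means $\mu_1,\dots,\mu_s\in(0,2)$. It is convex, and it is differentiable because the maximising path is almost surely unique. By stationarity it is integrable over $h$. Convexity then justifies differentiating under the expectation, and the derivative we want is $\E[F\,\partial_1(\psi_1-\psi_0)(1,\dots,1)]$.

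Restrict the maximum in \eqref{e:dual} to $z\le z_0$. It becomes a departure time from $s$ initially empty exponential queues in series, with arrival times $-H(z_0)<-H(z_0-1)<\cdots$. For any arrival times, the law of the departure process does not depend on the order of the servers \cite{Web}. Letting $z_0\to\infty$ shows that $\psi_x$ is symmetric. Finally, $\sum_k\partial_k\psi_x(1,\dots,1)$ is the derivative under multiplication of all dual weights by a common factor, which is the expected weight of the maximising path. Hence
\[
\partial_1\psi_x(1,\dots,1)=s^{-1}\,\E\big[H(Z(w_x))-H(w_x)\mid h\big].
\]
Subtract the cases $x=1$ and $x=0$.
\end{proof}

We next show that each dyadic range of $s$ contributes a bounded amount, even when $\E F$ is exponentially small in the number of scales.

\begin{proposition}\label{p:sum}
Let $K$ be a large integer, $t_*=\lceil e^K\rceil$, and
\[
V=\sum_{s=1}^{K-1}\xi(v_s)+\sum_{s=K}^{2t_*}\frac{D_s}{s}.
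\]
Then $\E[FV]\le CK\,\E F+Ce^{-K}$.
\end{proposition}
\begin{proof}
If $X\ge0$ and $\E e^{cX}\le e^{CK}$, then truncating $X$ at a large multiple of $K$ gives
\begin{equation}\label{e:trunc}
\E[FX]\le CK\,\E F+Ce^{-K}.
\end{equation}
This handles the first sum. Call the second sum $\Lambda$.

Let $n$ run over the $O(K)$ numbers $K,2K,4K,\dots$ not exceeding $2t_*$. Let $\cN_n$ be the variable of Lemma \ref{l:loc} for the rows of $v_s$, $n\le s<2n$. Let $Z_n$ be the largest $|Z(\langle x,-s\rangle)|$ over these $s$ and $x\in\{0,1\}$, and put $Y_n=n^{-2/3}(H(Z_n)-H(-Z_n))$. Each $y$ appears in \eqref{e:D} for at most $\cN_n$ of these $s$. By Young's inequality,
\begin{equation}\label{e:young}
\sum_{n\le s<2n}\frac{D_s}s\le(n^{-1/3}\cN_n)Y_n\le(n^{-1/3}\cN_n)^{3/2}+Y_n^3 .
\end{equation}
The $\cN_n$ are independent, so by Lemma \ref{l:loc} the bound \eqref{e:trunc} applies to $\sum_n(n^{-1/3}\cN_n)^{3/2}$.

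To treat $Y_n$ we restrict $h$. For $l\ge1$, let $M_l$ be the larger of the oscillations of $h$ on $[2^{l-1},2^l]$ and on $[-2^l,-2^{l-1}]$. Let $M_0$ be its oscillation on $[-1,1]$. The variables $a_l=\phi_{2^l}(M_l)$ are independent, and $\E e^{ca_l}\le C$ by Bernstein's maximal inequality. So for a suitable $C$ the event
\[
\cH=\Big\{\sum_{2^l\le2t_*}a_l\le CK,\quad |h(z)|\le|z|^{2/3}\text{ for all }|z|>t_*\Big\}
\]
has probability at least $1-e^{-4K}$. Put $b_l=\sum_{i\le l}2^{(i-l)/2}a_i$ for $2^l\le2t_*$. Since $M_l\le\sqrt{2^la_l}+a_l$, Cauchy--Schwarz shows that on $\cH$
\begin{equation}\label{e:hb}
\sum_lb_l\le CK,\qquad |h(z)|\le C\sqrt{2^lb_l}+CK\quad\text{for }|z|\le2^l .
\end{equation}
In particular $Y_n\le Cn^{-2/3}(Z_n+K)$ on $\cH$.

By Lemma \ref{l:exit}, on $\cH$ each $Z$ in the definition of $Z_n$ satisfies
\[
\phi_n(Z)\le C\big(\cR_nn^{1/3}+K+|h(Z)|\big),
\]
where $\cR_n$ is independent of $h$ and has bounded third moment. If $|Z|>t_*$, the last term can be absorbed into the left side. Otherwise apply \eqref{e:hb} with the least possible $l$. There are three cases.
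\begin{itemize}
\item If $\phi_n(Z)\le C\cR_nn^{1/3}$, then $|Z|\le C(1+\cR_n)n^{2/3}$.
\item If $\phi_n(Z)\le CK$, then $|Z|\le C\sqrt{Kn}$, because $n\ge K$.
\item Suppose $\phi_n(Z)\le C\sqrt{2^lb_l}$. If $|Z|\ge n$, then $|Z|\le Cb_l\le CK$, and we are in the previous case. If $0<|Z|<n$, then $8^ln^{-2}\le Cb_l$.
\end{itemize}
Therefore, on $\cH$,
\[
Y_n^3\le C(1+\cR_n)^3+CK^{3/2}n^{-1/2}+C\sum_l8^ln^{-2}\,\mathbf 1[8^ln^{-2}\le Cb_l].
\]
Summed over $n$, the last two terms give geometric series, with total at most $CK+C\sum_lb_l\le CK$. Since $\cR_n$ is independent of $h$, we get $\E[F\mathbf 1_{\cH}\sum_nY_n^3]\le CK\,\E F$.

It remains to bound $\E[\Lambda\mathbf 1_{\cH^c}]$. Use Lemma \ref{l:exit} with $n=s$, the inequality $\phi_s(y)\ge|y|-s$, and the exponential tail of $\sup_z(|h(z)|-c_0|z|/2)$. These give $\|D_s\|_2\le Cs$. Hence $\E[\Lambda\mathbf 1_{\cH^c}]\le Ct_*e^{-2K}\le Ce^{-K}$.
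\end{proof}

\section{Proof of the main theorem}\label{s:main}

\subsection{The upper bound}

Fix a large $N$. For $1\le j\le N+1$, let $G_j$ be the value of $H(\mathbf N)$ recomputed from row $0$ after reinforcing the diagonal vertices in rows $j,\dots,N$. Put
\[
X_j=G_j-G_{j+1}\ge0,\qquad \bar x=N^{-1}\sum_{j=1}^N\E X_j .
\]
We have $G_1\ge L^{[0]}(\mathbf 0,\mathbf N)$ and $\E G_{N+1}=4N$. So \eqref{e:super} gives $\Xi(\e)\le\liminf_N\bar x$.

The variable $X_j$ depends on the rows below $j$ only through the increments of $H$ on row $j-1$. Its conditional expectation $F_j$ given those rows is thus a function of these increments, with $0\le F_j\le\E\zeta\le1$.

For $i<j$ define
\[
r_{ij}(\mu)=\Cov_\mu(\xi(\mathbf i),G_j),\qquad q_i=r_{i,i+1}(1),\qquad\bar q=N^{-1}\sum_{i=1}^Nq_i,
\]
where row $i$ has mean $\mu$. Let $\omega_0,\omega_1,\dots$ be fresh exponentials of mean $1$. For $\xi$ exponential of mean $\mu$ and $G$ Lipschitz,
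\begin{equation}\label{e:sb}
\Cov(\xi,G(\xi))=\mu\,\E[G(\xi+\mu\omega_0)-G(\xi)]=\mu\,\E[\xi G'(\xi)].
\end{equation}
Let $d_i\ge0$ be the amount by which the best path through $\mathbf i$ falls short of $G_{i+1}$. Then $X_i=(\zeta(\mathbf i)-d_i)^+$, so $\E X_i=\frac{\e}{1-\e}\E e^{-(1-\e)d_i}$. Also $q_i=\E(\omega_0-d_i)^+=\E e^{-d_i}$ by \eqref{e:sb}. Jensen's inequality gives
\begin{equation}\label{e:xq}
\bar x\le2\e\,\bar q^{\,1-\e}.
\end{equation}

Proposition \ref{p:id} concerns the derivative of a covariance. The next lemma relates it to the covariance itself. The coupling in its proof is similar in spirit to the rate-changing maps of \cite{PS}.

\begin{lemma}\label{l:mono}
For $i<j\le N$, let $p_{ij}$ be the probability that the maximising path for $G_j$ visits $\mathbf i$. Then $r_{ij}(1)\le r_{ij}'(1)\le Cp_{ij}^{1/8}$.
\end{lemma}
\begin{proof}
Write $A(m)=H(m,i-1)$ and $B(m)=H(m,i)$. Then $G_j=\Phi(B)$, where $\Phi(B)=\max_m\{B(m)+Q(m)\}$ and $Q$ is determined by the rows above $i$. Define $B^\mu(m)=B(m)$ for $m<i$, $B^\mu(i)=B(i)+\mu\omega_0$, and for $m>i$
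\[
B^\mu(m)=\begin{cases}B(m)&\text{if }B(m)>B^\mu(m-1),\\ B^\mu(m-1)+\mu\omega_{m-i}&\text{otherwise.}\end{cases}
\]
By induction $B^\mu\ge B$. Condition on $A$ and on both sequences up to $m-1$, where $m>i$. By lack of memory, $B^\mu(m)-\max\{B^\mu(m-1),A(m)\}$ is then exponential of mean $\mu$. So $B^\mu$ has the law of row $i$ after adding $\mu\omega_0$ to $\xi(\mathbf i)$. By \eqref{e:sb},
\[
r_{ij}(\mu)=\mu f(\mu),\qquad f(\mu)=\E_\mu[\Phi(B^\mu)-\Phi(B)].
\]
The difference $\Phi(B^\mu)-\Phi(B)$ depends on $B$ only through its increments, whose law does not involve $\mu$. For fixed $B$ and $\omega$, the sequence $B^\mu$ is nondecreasing in $\mu$, again by induction. Hence $f$ is nondecreasing.

Let $\omega_0,\dots,\omega_{\tau-1}$ be the variables used before $B^\mu$ rejoins $B$. The increments of $B$ have mean $2$, so $\tau$ has exponential tails, uniformly for $\mu\le3/2$. At $\mu=1$, the variable $U=\Phi(B^1)-\Phi(B)$ lies in $[0,\sum_{k<\tau}\omega_k]$ and has mean $r_{ij}(1)$. Differentiating the density of $(\mu\omega_k)_{k<\tau}$ shows that $f$ is differentiable, with
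\[
0\le f'(1)=\E\Big[U\sum_{k<\tau}(\omega_k-1)\Big]\le C\|U\|_2\le C(\E U)^{1/4}(\E U^3)^{1/4}\le Cr_{ij}(1)^{1/4}.
\]
Now $r'_{ij}(1)=r_{ij}(1)+f'(1)$. The last expression in \eqref{e:sb} gives $r_{ij}(1)\le(2p_{ij})^{1/2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:main}]
Let $K,t_*$ be as in Proposition \ref{p:sum}, and let $i\le N-2t_*$ and $t_*\le t\le2t_*$. We have $r_{ij}(\mu)-r_{i,j+1}(\mu)=\Cov_\mu(\xi(\mathbf i),F_j)$. Telescope this identity up to $j=i+K$, apply Lemma \ref{l:mono}, and then telescope its derivative up to $j=i+t$:
\begin{align*}
q_i&\le\sum_{s=1}^{K-1}\Cov(\xi(\mathbf i),F_{i+s})+r'_{i,i+K}(1)\\
&\le\sum_{s=1}^{K-1}\E[\xi(\mathbf i)F_{i+s}]+\sum_{s=K}^{t-1}\frac d{d\mu}\Big|_{\mu=1}\Cov_\mu(\xi(\mathbf i),F_{i+s})+Cp_{i,i+t}^{1/8}.
\end{align*}
Bound the middle terms by Proposition \ref{p:id}, average over $i$ and $t$, and group the terms by $j=i+s$. The terms containing $F_j$ total at most $\E[F_jV_j]$, where $V_j$ is $V$ translated by $(j-1,j-1)$. Proposition \ref{p:sum} applies to this expectation.

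Below row $j$, the maximising path for $G_j$ is an unperturbed geodesic. So $\sum_tp_{j-t,j}\le Ct_*^{1/3}$ by Lemma \ref{l:loc}. By concavity, the average of $p_{i,i+t}^{1/8}$ is at most $Ct_*^{-1/12}$. Since $q_i\le1$ for the remaining $i$, we obtain
\[
\bar q\le CK\bar x+Ce^{-K/12}+2t_*/N .
\]
Take $K=\lfloor c_1/\e\rfloor$ with $c_1$ small. If $\bar q>e^{-K/13}$, then $\bar q^{-\e}\le2$, and \eqref{e:xq} gives $CK\bar x\le\bar q/2$. This contradicts the last display for small $\e$ and large $N$. So $\bar q\le e^{-K/13}$, and \eqref{e:xq} gives $\Xi(\e)\le e^{-K/26}$.
\end{proof}

\subsection{The lower bound}

\begin{definition}
A \emph{$(\beta,\delta)$-detour of size $\rho$} for a path $\gamma$ at row $t$ is a path $\gamma'\ge\gamma$ with the same endpoints, which has the same positions as $\gamma$ outside an interval of rows $J\subset(t-\rho,t+\rho)$, and such that:
\begin{enumerate}
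\item[(1)] the weight of $\gamma'$ is at least that of $\gamma$ minus $\delta\rho^{1/3}$;
\item[(2)] the positions $\gamma(k),\gamma'(k)$ for $k\in J$ all lie in an interval of length $\rho^{2/3}$;
\item[(3)] some fixed interval of length $\beta\rho^{2/3}$ lies between $\gamma(k)$ and $\gamma'(k)$ for $\beta\rho$ consecutive rows $k$.
\end{enumerate}
\end{definition}

The following estimate is proved in Section \ref{s:det}. It is important that $\beta$ does not depend on $\delta$.

\begin{proposition}\label{p:det}
For all $\eta>0$ and $M\ge1$ there are $\beta,C_1>0$ with the following property. Suppose that $0<\delta\le1$, $\rho_0\ge1$ and
\begin{equation}\label{e:scales}
n\ge\rho_0e^{C_1/\delta},\qquad\delta\rho_0^{1/3}\ge C_1\log n .
\end{equation}
Then with probability at least $1-\eta$, every geodesic from row $-n$ to row $n$ with endpoint offsets in $[-Mn^{2/3},Mn^{2/3}]$ has a $(\beta,\delta)$-detour at row $0$ of size in $[\rho_0,n]$.
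\end{proposition}

Let $\lambda=\lceil\e^{-3}\rceil$, and let $\cB$ be the square of vertices whose coordinates are at most $\exp(\e^{-2})$ in absolute value. Let $\Omega$ be the event that all $u,v\in\cB$ that are $n\ge1$ rows apart satisfy
\begin{align}
\bL(u,v)&\le\lambda n^{1/3}-c_0\phi_n(\Delta),\label{e:O1}\\
\bL(u,v)&\ge-\lambda^2n^{1/3}\qquad\text{if }n\ge8\lambda^3\text{ and }|\Delta|\le\lambda n^{2/3}.\label{e:O2}
\end{align}
By Lemma \ref{l:tails}, $\P[\Omega]\to1$ as $\e\to0$. Call $u,v\in\cB$ an \emph{$s$-pair} if $v$ is $s$ rows above $u$ and $|\Delta|\le\lambda s^{2/3}$. We first spread detours along every geodesic, by a percolation argument of the kind used in \cite{BSS}.

\begin{lemma}\label{l:many}
There are universal $\beta,C_1>0$ such that the following holds for small $\e$. Assume \eqref{e:scales}, and let $s'=\lambda^4n$. On $\Omega$, outside an event of probability $e^{-\lambda}$, the geodesic of every $s'$-pair has $(\beta,\delta)$-detours at half or more of its rows. Their sizes $\rho$ lie in $[\rho_0,n]$, and the intervals $[t-\rho,t+\rho]$ lie between the rows of the endpoints.
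\end{lemma}
\begin{proof}
Fix the pair $u,v$, with geodesic $\gamma$. Cut at rows $t_0<\dots<t_m$ spaced $2n$ apart, leaving between $1$ and $2n$ rows at each end. Thus $m=\lambda^4/2+O(1)$, and there are $2n$ choices of $t_0$. Divide the offsets into segments of length $n^{2/3}$. Let $k_i$ be the index of the segment containing $\gamma(t_i)$, and $k_{-1}$ that of $u$.

Let $X_{i,k}$ be the maximum of $n^{-1/3}(\bL(w,w')+c_0\phi_n(\Delta))$ over $w$ in segment $k$ of row $t_{i-1}$ and $w'$ in row $t_i$. Let $Y_{i,k}$ indicate failure of the event of Proposition \ref{p:det}, translated to these rows and centred on segment $k$. Variables with different $i$ are independent. Apply \eqref{e:O2} to the whole of $\gamma$ and \eqref{e:O1} to its two end pieces. This gives
\begin{equation}\label{e:pe}
-m\le n^{-1/3}\bL(u,v)\le\sum_{i=1}^mX_{i,k_{i-1}}-c_0\sum_{i=0}^m|k_i-k_{i-1}|+Cm .
\end{equation}
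By Lemma \ref{l:tails}(i), $\E e^{2\alpha X_{i,k}}\le C$ for some $\alpha>0$. Choose $\eta=e^{-2\alpha M}$. Then $\E e^{\alpha(X_{i,k}+MY_{i,k})}\le C$, with $C$ independent of $M$. Sum exponential moments over all sequences $(k_0,\dots,k_m)$ and use Markov's inequality. With probability at least $1-e^{-m}$, every sequence satisfies
\[
\sum_{i=1}^m(X_{i,k_{i-1}}+MY_{i,k_{i-1}})-\frac{c_0}2\sum_{i=0}^m|k_i-k_{i-1}|\le Cm .
\]
Together with \eqref{e:pe}, this gives $M\sum_iY_{i,k_{i-1}}+\frac{c_0}2\sum_i|k_i-k_{i-1}|\le Cm$ along $\gamma$. For a large universal $M$, at least nine tenths of the indices $i$ therefore have $Y_{i,k_{i-1}}=0$ and $|k_i-k_{i-1}|\le M-1$. Each of these gives a detour at row $t_i-n$. Take a union bound over $t_0$ and over the pairs.
\end{proof}

Let $\mathsf S(s,g)$ be the statement that every $s$-pair satisfies
\[
\sum_{a:\,|a-ad(u)|\le\lambda^2s^{2/3}}\big(L^{[a]}(u,v)-L(u,v)\big)\ge gs .
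\]
All terms in this sum are nonnegative. The inductive step is deterministic.

\begin{lemma}\label{l:step}
Let $\e$ be small and $s\ge\lambda^4$. Put
\[
\delta=\min\{1,\beta g/8\},\qquad\rho_0=\lambda^4s,\qquad n=\rho_0\lceil e^{C_1/\delta}\rceil,\qquad s'=\lambda^4n .
\]
Suppose that $\Omega$ and the conclusion of Lemma \ref{l:many} hold. Then $\mathsf S(s,g)$ implies $\mathsf S(s',(1+\beta/30)g)$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the geodesic of an $s'$-pair $u,v$. Choose detours greedily, largest first, so that the intervals $[t_i-\rho_i,t_i+\rho_i]$ are disjoint. Every row carrying a detour is within $2\rho_i$ of some $t_i$. Hence
\[
s'/10\le\sum_i\rho_i\le s' .
\]
Let $J_i$ be the corresponding intervals of rows, and let $\gamma'$ be the path that takes all the chosen detours.

Cut the rows into $b_*=s'/s$ blocks of $s$ rows. Call a block \emph{regular} if both $\gamma$ and $\gamma'$ change position by at most $\lambda s^{2/3}$ across it. By \eqref{e:O2} and property (1), both paths have centred weight at least $-\lambda^2(s')^{1/3}-\sum_i\rho_i^{1/3}\ge-2b_*s^{1/3}$. Summing \eqref{e:O1} over the blocks shows that at most $Cb_*/\lambda$ blocks are irregular.

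Put $m=\lambda^2s^{2/3}$, so that $m\le\lambda^{-2/3}\rho_i^{2/3}$. Call a block \emph{inner} for $i$ if both its end rows lie in $J_i$. Let $y\le y'$ denote the positions of $\gamma,\gamma'$ at the start of a block. By averaging, we can choose $z_i$ in the middle third of the interval in (3) so that at most $C\lambda^{-2/3}\rho_i/s$ inner blocks have $|y-z_i|\le m$. Let $A_i$ be the set of offsets in $(z_i,z_i+2\rho_i^{2/3}]$.

For each offset $a$, let $\gamma^a$ be the path that takes detour $i$ exactly when $a\in A_i$. Let $w^a_0,\dots,w^a_{b_*}$ be its points on the rows bounding the blocks. Then
\begin{equation}\label{e:switch}
L^{[a]}(u,v)-L(u,v)\ge\sum_b\big(L^{[a]}-L\big)(w_b^a,w_{b+1}^a)-\sum_{i:\,a\in A_i}\delta\rho_i^{1/3}.
\end{equation}
We sum this over $|a-ad(u)|\le\lambda^2(s')^{2/3}$. By \eqref{e:O1} and \eqref{e:O2}, $\gamma$ stays within $C\lambda(s')^{2/3}$ of $ad(u)$. So this range contains every offset within $m$ of a position of $\gamma$ or $\gamma'$.

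We now apply $\mathsf S(s,g)$ to the regular blocks. One whose end rows lie in no $J_i$ contributes at least $gs$. One that is inner for $i$ contributes $gs$ along $\gamma$ if $y<z_i-m$, since the offsets within $m$ of $y$ then lie outside $A_i$. It contributes $gs$ along $\gamma'$ if $y'>z_i+m$, since by (2) the offsets within $m$ of $y'$ then lie in $A_i$. At least one of these conditions holds unless $|y-z_i|\le m$. By (3), \emph{both} hold for at least $\beta\rho_i/s-2$ inner blocks. Each $J_i$ accounts for at most two blocks of neither kind. The sum of \eqref{e:switch} is therefore at least
\begin{align*}
&gs\Big(b_*-\frac{Cb_*}\lambda+\sum_i\Big(\frac{\beta\rho_i}s-4-\frac{C\rho_i}{\lambda^{2/3}s}\Big)\Big)-2\delta\sum_i\rho_i\\
&\qquad\ge gs'\Big(1-\frac C\lambda\Big)+\frac{\beta g}2\sum_i\rho_i\ge\Big(1+\frac\beta{30}\Big)gs' .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:main}]
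Let $s_0=\lambda^4$ and $g_0=\e/2$. The geodesic of an $s_0$-pair has at least $s_0$ vertices. Their offsets are within $2s_0\le\lambda^2s_0^{2/3}$ of $ad(u)$. The geodesic is independent of $\zeta$, so its total $\zeta$-weight is at least $\e s_0/2$, except with probability $e^{-c\e s_0}$. By a union bound, $\mathsf S(s_0,g_0)$ holds with probability tending to $1$.

Define $s_k,g_k,\delta_k$ by iterating Lemma \ref{l:step}, so that $g_k=(1+\beta/30)^k\e/2$. Stop at the first $k$ with $g_k\ge\lambda^7$, and put $s=s_k$. This takes $O(\log\lambda)$ steps, and
\[
\log s\le\sum_{j<k}\frac{C_1}{\delta_j}+C(\log\lambda)^2\le\frac C\e .
\]
In particular $\mathbf s\in\cB$. Condition \eqref{e:scales} holds at every step, because $\delta\ge c\e$, $\rho_0\ge\lambda^8$ and $\log n\le C/\e$. So $\mathsf S(s,\lambda^7)$ holds with probability at least $1/2$.

Take expectations for the pair $\mathbf 0,\mathbf s$. Some deterministic $a$ with $|a|\le\lambda^2s^{2/3}$ satisfies
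\[
\E L^{[a]}(\mathbf 0,\mathbf s)\ge\E L(\mathbf 0,\mathbf s)+\lambda^5s^{1/3}/6 .
\]
Join $\langle a,-s\rangle$ to $\mathbf 0$, and $\mathbf s$ to $\langle a,2s\rangle$, by unperturbed geodesics. Lemma \ref{l:tails}(iii) gives
\[
\E L^{[a]}(\langle a,-s\rangle,\langle a,2s\rangle)\ge12s+\big(\lambda^5/6-\lambda^4-C\big)s^{1/3}\ge12s+s^{1/3}.
\]
By translation invariance and \eqref{e:super}, $\Xi(\e)\ge s^{-2/3}/3\ge e^{-C/\e}$.
\end{proof}

\section{Existence of nearly optimal detours}\label{s:det}

This section proves Proposition \ref{p:det}. Constants may now depend on $\eta$ and $M$, but not on $\delta,\rho_0,n$. Note that \eqref{e:scales} makes $\rho_0$ and $n$ large when $C_1$ is large.

Call $u,v$ \emph{admissible} if they are endpoints as in the proposition. We identify $y\in\Z$ with $(y,0)$. The geodesic $\gamma$ from $u$ to $v$ has $\gamma(0)$ equal to the maximiser of
\[
S_{u,v}(y)=L(u,y)+L(y,v).
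\]
Rotating the lattice by a half turn gives Busemann functions for the passage times $L(y,\cdot)$ towards the north-east. They depend only on the rows above $0$. Denote their values on row $0$ by $\tilde H^\theta(y)$, and put $\tilde I^\theta(y)=\tilde H^\theta(y-1)-\tilde H^\theta(y)$. Write $\tilde H=\tilde H^0$, normalised by $\tilde H(0)=0$, and $\tilde h(z)=\tilde H(z)+2z$. Then $h$ and $\tilde h$ are independent centred random walks of step variance $4$. Put $S=h+\tilde h$.

\subsection{Comparison with the stationary profile}

We first replace all admissible endpoints by the single profile $S$. The comparison with two Busemann functions, and the independence of the resulting left and right walks, follow Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}.

\begin{lemma}\label{l:conf}
There are $M_1,\kappa>0$ such that the following holds for large $n$, with probability at least $1-\eta/2$. Partition $\Z$ into intervals of length $\kappa n^{2/3}$, called cells. For all admissible $u,v$ we have $|\gamma(0)|\le M_1n^{2/3}$, and both $L(u,\cdot)-H$ and $L(\cdot,v)-\tilde H$ are constant on the cell containing $\gamma(0)$.
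\end{lemma}
\begin{proof}
Every admissible geodesic lies between the two extreme ones. So by Lemma \ref{l:tails}, the first claim holds with probability $1-\eta/8$ for a suitable $M_1$.

Let $\theta=M_2n^{-1/3}$ with $M_2$ large, and consider the range $|y|\le(M_1+3)n^{2/3}$. By Lemma \ref{l:bus}(ii) and planarity, with probability $1-\eta/8$ the backward geodesics of $H^\theta$ from this range pass to the right of all admissible $u$, those of $H^{-\theta}$ pass to the left, and the rotated statements hold as well. Exchanging paths where they cross gives, throughout the range,
\[
I^{-\theta}(y)\le L(u,y)-L(u,y-1)\le I^\theta(y),\qquad\tilde I^{-\theta}(y)\le L(y-1,v)-L(y,v)\le\tilde I^\theta(y).
\]
So the increments of $S_{u,v}$ lie between those of the walks $S^-$ and $S^+$ with steps $I^{-\theta}-\tilde I^\theta$ and $I^\theta-\tilde I^{-\theta}$. Put $\sigma=\kappa^{0.45}n^{1/3}$. For small $\kappa$ and large $n$, with probability $1-\eta/8$ both walks oscillate by at most $\sigma$ on every cell in the range. The same is then true of $S_{u,v}$.

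Suppose that these events hold and the second claim fails on a cell $[y_0,y_1]$. Since $S_{u,v}$ attains its maximum in that cell, three things happen:
\begin{enumerate}
\item[(a)] $S^+(y_0-x)-S^+(y_0)\le\sigma$ for $0\le x\le n^{2/3}$;
\item[(b)] $I^\theta\ne I^{-\theta}$ or $\tilde I^\theta\ne\tilde I^{-\theta}$ somewhere in $(y_0,y_1]$;
\item[(c)] $S^-(y_1+x)-S^-(y_1)\le\sigma$ for $0\le x\le n^{2/3}$.
\end{enumerate}
Consider the queue of Lemma \ref{l:bus}(iii). By Burke's theorem, the sojourn time of customer $y_0$ is exponential of rate at most $\theta$, and is independent of the inter-departure times up to $y_0$. Both are independent of the later inputs. Whether $I^\theta\ne I^{-\theta}$ somewhere in $(y_0,y_1]$ depends only on this sojourn time and the inputs in $(y_0,y_1]$. The same holds, with left and right exchanged, for the independent rotated queue. Hence (a), (b) and (c) are independent.

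By Donsker's theorem, (a) and (c) each have probability at most $C\kappa^{0.45}$ for large $n$. For (b), the server must become idle. This requires the sojourn time to be less than the maximum of a walk of $\kappa n^{2/3}$ steps with drift $2\theta$. That maximum has mean at most $C\kappa^{1/2}n^{1/3}$, so (b) has probability at most $C\kappa^{1/2}$. Summing over the $O(1/\kappa)$ cells gives $C\kappa^{0.4}$, which is below $\eta/8$ for small $\kappa$.
\end{proof}

\subsection{Second peaks of the profile}

Let $R$ consist of two independent three-dimensional Bessel processes started from $0$, one on each half-line. Let $U$ be an independent two-sided Brownian motion, and put $f_\pm=-R\pm U$. For a function $f$ and parameters $A,d,r,\ell$, consider the conditions
\begin{align}
|f(z)|&\le A\sqrt r\,(1+|z|/r)^{2/3}\quad\text{for all }z,\label{e:reg}\\
\max\{f(-2\ell),f(2\ell)\}&\le\min_{|z|\le\ell}f(z)-d\sqrt\ell .\label{e:dip}
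\end{align}

\begin{lemma}\label{l:bes}
For $\eta',d>0$ there are $A,C_2$ such that the following holds for every $\delta\in(0,1]$. With probability at least $1-\eta'$, there are $r\in[1,e^{C_2/\delta}]$ and $\ell\in[2r,Ar]$ for which $R(r)\le\delta\sqrt r$ and both $f_\pm$ satisfy \eqref{e:reg} and \eqref{e:dip}.
\end{lemma}
\begin{proof}
By Pitman's theorem \cite{Pit}, the excursions of $R|_{[0,\infty)}$ above its future infimum, indexed by their level $j$, form It\^o's Poisson process of Brownian excursions. The pairs $(j,t)$ of level and length have intensity $c\,t^{-3/2}\,dj\,dt$. Call an excursion a \emph{candidate} if $1\le t\le e^{C_3/\delta}$ and $j\le\delta\sqrt t$. The number of candidates is Poisson with mean $cC_3$. Fix $C_3$ so that a candidate exists with probability at least $1-\eta'/2$.

Let $r\ge t$ be the time at which a candidate ends. Then $R(r)=j\le\delta\sqrt r$. Call the candidate \emph{bad} if $r>At$, or if there is no $\ell\in[2r,Ar]$ for which \eqref{e:reg} and \eqref{e:dip} hold. By the Mecke formula, it suffices to show that an excursion inserted at $(j,t)$ is bad with probability tending to $0$ as $A\to\infty$, uniformly over $j\le\sqrt t$. The expected number of bad candidates is then below $\eta'/2$ for a suitable $A$.

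Rescale so that $t=1$ and $j\le1$. After the insertion, $R|_{[0,\infty)}$ consists of a Bessel process up to its last visit to $j$, then a normalised excursion, then an independent Bessel process. The last two pieces are raised by $j$. So $r$ and $\sup_{[0,r]}|f_\pm|$ are tight, uniformly in $j$. Cutting out $[0,r]$ and rejoining the ends leaves a pair $f'_\pm$ with the original law of $f_\pm$. The law of the iterated logarithm now gives \eqref{e:reg}.

For \eqref{e:dip}, consider the event that, for both signs,
\[
\max_{3\ell/2\le|z|\le2\ell}f'_\pm(z)\le\min_{|z|\le\ell}f'_\pm(z)-2d\sqrt\ell .
\]
Its probability is positive and does not depend on $\ell$. By ergodicity of Brownian scaling, it almost surely occurs for arbitrarily large $\ell$. It implies \eqref{e:dip} once $\ell\ge2r$ and $d\sqrt\ell\ge2\sup_{[0,r]}|f_\pm|$.
\end{proof}

\begin{lemma}\label{l:peak}
Fix a cell $Q$ meeting $[-M_1n^{2/3},M_1n^{2/3}]$, and let $y$ maximise $S$ on $Q$. Put $r_0=\rho_0^{2/3}$. For $\eta',d>0$ there are $A,C_2$ such that, if $C_1$ is large, the following holds with probability at least $1-\eta'$. There are integers $y_*$, $r\in[r_0,r_0e^{C_2/\delta}]$ and $\ell\in[2r,Ar]$ such that
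\[
|y-y_*|\le r/10,\qquad y_*+r\in Q,\qquad S(y)-S(y_*+r)\le4\delta\sqrt r,
\]
and both $h(y_*+\cdot)-h(y_*)$ and $\tilde h(y_*+\cdot)-\tilde h(y_*)$ satisfy \eqref{e:reg} and \eqref{e:dip}.
\end{lemma}
\begin{proof}
Below, each statement holds with probability as close to $1$ as we wish, for suitable constants. By \cite{KMT}, we can couple $h$ and $\tilde h$ with $\sqrt2(W+U)$ and $\sqrt2(W-U)$ so that the errors at $z$ are $O(\log(2+|z|))$. Here $W,U$ are independent two-sided Brownian motions. Let $y_*$ maximise $W$ on $Q$.

Given $y_*$, the two sides of $W(y_*)-W(y_*+\cdot)$ are independent meanders \cite{Den}. A meander has density proportional to the reciprocal of its endpoint with respect to the Bessel process \cite{Imh}. So for small $\kappa'$, the window $|z|\le\kappa'|Q|$ around $y_*$ lies in $Q$, and on it the pair
\[
\big(W(y_*)-W(y_*+z),\ U(y_*+z)-U(y_*)\big)
\]
is close to $(R,U)$ in total variation. Apply Lemma \ref{l:bes} with lengths measured in units of $r_0$. For large $C_1$, the first part of \eqref{e:scales} makes $r$ and $\ell$ an arbitrarily small fraction of $\kappa'|Q|$. Outside the window, $W$ and $U$ move by $O(|Q|^{-1/6}|z|^{2/3})$, which is less than $r^{-1/6}|z|^{2/3}$. So \eqref{e:reg} holds there as well.

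On $Q$, the coupling and rounding errors are $O(\log n)$, and $\log n\le\delta\sqrt{r_0}/C_1$. After enlarging $A$, conditions \eqref{e:reg} and \eqref{e:dip} therefore pass to $h$ and $\tilde h$; the factor $\sqrt2$ leaves room in \eqref{e:dip}. Also
\[
S(y)-S(y_*+r)\le2\sqrt2\,\delta\sqrt r+O(\log n)\le4\delta\sqrt r .
\]
Finally, by transience and scaling of $R$ and uniqueness of the maximiser, $W(y_*)-W\ge c\sqrt{r_0}$ at all points of $Q$ at distance at least $r_0/20$ from $y_*$. This exceeds the coupling error, so $|y-y_*|\le r/10$.
\end{proof}

\subsection{Shape of the detour}

\begin{proof}[Proof of Proposition \ref{p:det}]
By Lemma \ref{l:conf} there are only $O(M_1/\kappa)$ relevant cells. It suffices to treat one cell $Q$ with failure probability $O(\eta')$, where $\eta'$ is a small multiple of $\eta\kappa/M_1$.

Put $n_\ell=(2\ell)^{3/2}$. By Lemma \ref{l:tails}, we can choose $d$ so that, for all large $\ell$,
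\begin{equation}\label{e:flat}
\P\Big[\max_{|z|\le2\ell}\big|\hat T_{\langle0,-n_\ell\rangle,(z,-1)}-4n_\ell-2z\big|\le\tfrac13d\sqrt\ell\Big]\ge1-\eta' .
\end{equation}
Apply Lemma \ref{l:peak}, choosing $(y_*,r,\ell)$ as a function of $(h,\tilde h)$. Condition on $(h,\tilde h)$, and translate so that $y_*=0$. The dual weights below row $0$, and their rotated counterparts above it, are still i.i.d. We examine the backward geodesics $\Gamma_y$ and $\Gamma_r$.

\emph{Coalescence.} Assume the event in \eqref{e:flat}, and let $w_0=\langle0,-n_\ell\rangle$. By \eqref{e:dip}, in the maximum \eqref{e:dual} for $w_0$ every $z\in[-\ell,\ell]$ is beaten by both $2\ell$ and $-2\ell$. For $z<z'$, the difference $\hat T_{w,(z',-1)}-\hat T_{w,(z,-1)}$ is nondecreasing as $w$ moves right along its row. So $z$ is beaten by $2\ell$ for every $w$ to the right of $w_0$, and by $-2\ell$ for every $w$ to its left. Thus no $w$ in row $-n_\ell$ has $Z(w)\in[-\ell,\ell]$. By \eqref{e:cross}, $\Gamma_y(-n_\ell)=\Gamma_r(-n_\ell)$.

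\emph{Range.} Apply Lemma \ref{l:exit} with depth $n_\ell\le(2Ar)^{3/2}$ and $x=\pm A_1r$. With probability $1-\eta'$, both variables $\cR$ are at most $C/\eta'$. If $|Z-x|=\alpha r$, then \eqref{e:reg} gives
\[
c_0\min\{\alpha^2(2A)^{-3/2},\alpha\sqrt r\}\le\cR\sqrt{2A}+2A(1+A_1+\alpha)^{2/3}.
\]
For large $A_1$ this forces $\alpha<A_1/2$. By \eqref{e:cross}, both geodesics have positions in $[-A_1r,A_1r]$ down to row $-n_\ell$.

\emph{Separation.} Apply Lemma \ref{l:exit} with depth $\kappa_1r^{3/2}$, for $x=r/3$ and $x=2r/3$. In the same way,
\[
c_0\min\{\alpha^2/\kappa_1,\alpha\sqrt r\}\le\cR+2A(2+\alpha)^{2/3}.
\]
For small $\kappa_1$ and large $r$ this forces $\alpha<1/5$. Since $y\le r/10$, \eqref{e:cross} gives $\Gamma_y(k)\le r/3$ and $\Gamma_r(k)>2r/3$ for $-\kappa_1r^{3/2}\le k<0$.

By rotation, the coalescence and range statements also hold for the forward geodesics of $\tilde H$ from $y$ and $r$, with probability $1-O(\eta')$.

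Now let $u,v$ be admissible with $\gamma(0)\in Q$, and assume the event of Lemma \ref{l:conf}. Then $S_{u,v}-S$ is constant on $Q$, so $\gamma(0)=y$. Let $\gamma'\ge\gamma$ be the best path from $u$ to $v$ with $\gamma'(0)=r$. Its weight is less than that of $\gamma$ by $S(y)-S(r)\le4\delta\sqrt r$. Moreover,
\[
L(u,r)-L(u,y)=H(r)-H(y).
\]
Each side is a finite signed sum of weights, taken over the two branches of a pair of geodesics. Almost surely, different signed sums have different values. So below row $0$, the branches on which $\gamma$ and $\gamma'$ differ are exactly those on which $\Gamma_y$ and $\Gamma_r$ differ. The same holds above row $0$ with the forward geodesics.

Take $\rho=A_2r^{3/2}$, where $A_2\ge64$ is large enough that $\rho>n_\ell+2$ and $\rho^{2/3}\ge2A_1r+2$. Then $\gamma'$ is a $(\beta,\delta)$-detour of size $\rho$, with $\beta=\frac12\min\{\kappa_1/A_2,\ A_2^{-2/3}/3\}$. None of these constants depends on $\delta$. Finally, $\rho_0\le\rho\le A_2\rho_0e^{3C_2/(2\delta)}\le n$ when $C_1$ is large.
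\end{proof}

\end{document}
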